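\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\renewcommand{\labelenumi}{\textup{(\textit{\alph{enumi}})}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\title{Invariant Subspaces for the Ces\`aro Operator\\ on the Hardy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quotation}\small\noindent\textbf{Abstract.}
We determine all invariant subspaces for the Ces\`aro operator on $H^2$. A generalized Fourier transform carries them into a Fock-type space on a half-plane, where they obey an analogue of Beurling's theorem: each is determined by its common zeros, a singular measure, and one parameter in $(-\infty,\infty]$. We also describe the zeros and measures that occur, and we characterize the cyclic vectors.
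\end{quotation}

\section{Introduction}

This paper gives a complete answer to the following question.

\begin{problem}
Let $H^2$ be the Hardy space of the unit disc, and let
\[
(\mathcal Cf)(z)=\frac1z\int_0^z\frac{f(\zeta)}{1-\zeta}\,d\zeta
\]
be the Ces\`aro operator, which replaces the Taylor coefficients of $f$ by their arithmetic means. Which subspaces of $H^2$ are invariant for $\mathcal C$?
\end{problem}

Invariant subspaces are always understood to be closed.

The operator theory of $\mathcal C$ goes back to Brown, Halmos, and Shields \cite{BHS}. Kriete and Trutt \cite{KT1,KT2} proved that $\mathcal C$ is subnormal by representing it as a multiplication operator, and they began the study of its invariant subspaces. Gallardo-Guti\'errez and Partington \cite{GP} related the problem to translations on a weighted $L^2$ space on the line. They constructed a large family of invariant subspaces and described those of finite codimension. Together with Ross \cite{GPR} they found the invariant model spaces and the invariant subspaces contained in them. A general theorem of Aleman, Richter, and Sundberg \cite{ARS} shows that the nonzero invariant subspaces in the Kriete--Trutt model have index one. To our knowledge, no description of the whole lattice has been given.

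We follow the method which Avelin \cite{Av}, building on Aleman and Korenblum \cite{AK}, applies to the operators $f\mapsto\int fg'$ when $g$ maps the disc onto a bounded convex domain. One pairs with the exponentials $e^{\lambda g}$, identifies the range of this transform with a Fock-type space, and studies near invariance (the possibility of dividing out zeros) in that space with the help of Hadamard factorization. We take $g(z)=\log(1-z)$, whose image is convex but unbounded. The transform is then essentially that of Kriete and Trutt. In contrast to \cite{Av}, the functions live on a half-plane, and an invariant subspace may have so many common zeros that Blaschke's condition fails.

Let $\Pi$ be the right half-plane. We always write $\lambda=x+iy$ and $\zeta=\xi+i\eta$. For $\lambda\in\Pi$ put
\[
e_\lambda(z)=(1-z)^{\lambda-1/2},\qquad
(\Psi f)(\lambda)=\Gamma(\lambda+\tfrac12)\br{f,e_{\bar\lambda}}.
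\]
Let $X$ consist of the holomorphic functions $G$ in $\Pi$ which belong to the Hardy space $H^2$ of every strip $0<x<R$ and satisfy
\begin{equation}\label{norm}
\|G\|^2=\sum_{n=0}^\infty\frac1{2\pi\,n!}\int_{\R}|G(\tfrac n2+iy)|^2\,dy<\infty .
\end{equation}
Let $\B$ be the class of holomorphic functions $F\not\equiv0$ in $\Pi$ such that
\[
\log|F(\lambda)|\le Cx\log(2+|\lambda|)
\]
for some $C$. We call $W\in\B$ a \emph{generalized inner function} if $|W|=1$ a.e.\ on $i\R$. Such a function need not be of bounded type in $\Pi$. A holomorphic function in $\Pi$ is \emph{locally Smirnov} if each point of $i\R$ is the centre of a half-disc in which the function belongs to the Smirnov class $N^+$. Put
\[
X_W=\{G\in X\colon G/W\text{ is locally Smirnov}\}.
\]
Thus $G\in X_W$ means that $G$ has the zeros of $W$ and is divisible by its singular factor on $i\R$. Nothing is required at infinity.

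\begin{thmA}\hfill
\begin{enumerate}
\item $\Psi$ is a unitary map of $H^2$ onto $X$ which transforms $\mathcal C$ into multiplication by $(\lambda+\frac12)^{-1}$.
\item For every generalized inner function $W$, the subspaces $X\cap WH^2(\Pi)$ and $X_W$ are closed and invariant.
\item Every nonzero invariant subspace of $X$ is of one of these two forms.
\end{enumerate}
\end{thmA}

The subspaces of finite codimension in \cite{GP} are the $X_W$ with $W$ a finite Blaschke product. Those found in \cite{GPR} inside model spaces are the $X\cap WH^2(\Pi)$ with $W$ equal to $e^{a\lambda}$ times an ordinary inner function.

The second theorem says which $W$ are needed and when two of the subspaces coincide. The \emph{divisor} of a function records its zeros and its singular measure on $i\R$, and the divisor of a subspace is the greatest common divisor of its elements; see Section~3. Write
\[
X_{W,a}=X\cap e^{a\lambda}WH^2(\Pi)\quad(a\in\R),\qquad X_{W,\infty}=X_W .
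\]

\begin{thmB}
Let $W$ be a generalized inner function.
\begin{enumerate}
\item $X_W\ne0$ if and only if $\log|W|-x\log^+x$ has a positive harmonic majorant in $\Pi$.
\item In that case there is $a_0\in(-\infty,\infty]$ such that the invariant subspaces with the same divisor as $W$ are exactly the $X_{W,a}$ with $-\infty<a\le a_0$. They increase strictly with $a$, and $X_{W,a_0}=X_W$.
\end{enumerate}
\end{thmB}

When $W$ has no singular factor, (\textit a) is a completeness criterion for the eigenvectors $e_\lambda$ of $\mathcal C^*$, or equivalently for systems $t^{\lambda_n}e^{-t}$, with complex exponents. For separated positive exponents there is a classical explicit criterion due to Fuchs \cite{Fu}.

\begin{corC}
A nonzero $f\in H^2$ is cyclic for $\mathcal C$ if and only if $\Psi f$ has no zeros in $\Pi$ and no singular measure on $i\R$, and $f$ lies in none of the model spaces $(S^\alpha H^2)^\perp$, where $S^\alpha(z)=\exp\{-\alpha(1+z)/(1-z)\}$ and $\alpha>0$.
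\end{corC}

Two tools are used to control the subspaces at infinity. The first is an entire function that measures the failure of near invariance. It comes from the proof of de~Branges' ordering theorem \cite{dB}, as adapted to Fock-type spaces by Aleman, Baranov, Belov, and Hedenmalm \cite{ABBH}. The second, which is the main new ingredient, is an estimate for the effect of removing a factor from a function of growth $e^{x\log x}$.

Section~2 sets up the model and proves (\textit a) of Theorem~A. Section~3 treats factorization and contains the proof of (\textit b). The remaining assertions are proved in Section~4, assuming the estimate just mentioned, which is established in Section~5.

\section{The Model Space}

Let $\mu$ be the measure on the lines $x=n/2$ for which \eqref{norm} is the norm of $L^2(\mu)$, and put $\Phi(x)=x\log^+x$. By an \emph{outer function} we mean an outer function $\vartheta$ in $\Pi$ with $|\vartheta|\le1$. If $F$ has boundary values in $L^2(i\R)$, then $\vartheta_F$ denotes the outer function with $\vartheta_F(1)>0$ and $|\vartheta_F|=1/\max(1,|F|)$ on $i\R$. For the standard theory of Hardy and Smirnov classes we refer to \cite{Du}.

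\begin{prop}\label{model}\hfill
\begin{enumerate}
\item Part (a) of Theorem~A holds, and $X$ has reproducing kernel $\Gamma(\lambda+\bar\zeta)$.
\item If $M\subset X$ is invariant, then $H^\infty(\Pi)M\subset M$. If $G\in X$ and $\vartheta G\in M$ for an outer function $\vartheta$, then $G\in M$. The elements of $M$ which are bounded on $i\R$ are dense in $M$.
\item If $G\in X$ and $G(\lambda)=0$, then $Q(w)=G(w)/(w-\lambda)$ belongs to $X$, and $\|Q\|\le C(1+1/x)\|G\|$ with an absolute constant $C$.
\end{enumerate}
\end{prop}

\begin{proof}
(\textit a) By the theorems of Paley--Wiener and Plancherel, $X$ consists of the Mellin transforms
\begin{equation}\label{mellin}
G(\lambda)=\int_0^\infty\varphi(t)t^{\lambda-1}\,dt,\qquad
\|G\|^2=\int_0^\infty|\varphi(t)|^2e^t\,\frac{dt}t<\infty .
\end{equation}
Evaluation at $\zeta$ is represented by $\varphi(t)=t^{\bar\zeta}e^{-t}$, which gives the kernel. Gauss' formula for ${}_2F_1(\frac12-\bar\zeta,\frac12-\lambda;1;1)$ reads
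\[
\br{e_{\bar\zeta},e_{\bar\lambda}}=\frac{\Gamma(\lambda+\bar\zeta)}{\Gamma(\lambda+\frac12)\Gamma(\bar\zeta+\frac12)} .
\]
The span of the $e_\lambda$ contains the polynomials, so $\Psi$ is unitary onto the space with kernel $\Gamma(\lambda+\bar\zeta)$. Finally, $(\mathcal C^*f)(z)=(1-z)^{-1}\int_z^1f$, and hence $\mathcal C^*e_\lambda=e_\lambda/(\lambda+\frac12)$.

(\textit b) The function $1-(\lambda+\frac12)^{-1}$ maps $\Pi$ conformally onto the disc. By Fej\'er's theorem, each element of $H^\infty(\Pi)$ is a bounded $\mu$-a.e.\ limit of polynomials in this function. The first assertion follows by dominated convergence. Let $\vartheta_n$ be outer with $\vartheta_n(1)>0$ and modulus $\min(1,n|\vartheta|)$ on $i\R$. Then $\vartheta_n/\vartheta\in H^\infty(\Pi)$ and $\vartheta_nG\to G$ in $X$. This proves the second assertion, and the choice $\vartheta=\vartheta_G$ proves the third.

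(\textit c) Clearly $Q$ is in $H^2$ of every strip. Let $q_n$ be the $n$th term of \eqref{norm} for $Q$. For $n=0$, and whenever $|n/2-x|\ge1/4$, it is at most $\max(16,x^{-2})$ times the corresponding term for $G$. At most one index $n\ge1$ remains. For this index, logarithmic convexity of the $L^2$ norms on vertical lines gives $q_n^2\le2q_{n-1}q_{n+1}$.
\end{proof}

\begin{lem}\label{bounds}\hfill
\begin{enumerate}
\item If $G\in X$, then $|G(\lambda)|\le\|G\|e^{\Phi(x)}$ for $x\ge1/2$, and
\[
\log|\vartheta_GG|\le\Phi(x)+2x\log^+\|G\|\qquad\text{in }\Pi .
\]
If $\|G\|\le1$, then $|\vartheta_G|\ge e^{-4}$ for $x\ge1/2$.
\item If $F$ is holomorphic in $\Pi$ and $\log|F|\le\Phi(x)-x$, then $F/(\lambda+1)\in X$, and its norm is bounded by an absolute constant.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound holds because $\Gamma(2x)\le e^{2\Phi(x)}$ for $x\ge1/2$. The second follows from it and from the three-lines theorem in $0<x<1/2$. For the third, $-\log|\vartheta_G|$ is at most the Poisson integral of $|G|^2$, which is at most $2\|G\|^2/x$. Part (\textit b) follows from \eqref{norm} and $n!\ge(n/e)^n$.
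\end{proof}

\section{Divisors and Examples of Invariant Subspaces}

Suppose $F\not\equiv0$ is meromorphic in $\Pi$ and of bounded type in a half-disc about each point of $i\R$. As $x\to0$, the measures $-\pi^{-1}\log|F(x+iy)|\,dy$ converge vaguely. We regard the limit as a measure on $i\R$ and denote its singular part by $s_F$. The \emph{divisor} of $F$ is the measure
\[
\dv F=s_F+\sum_{\zeta\in\Pi}2\xi\,\operatorname{ord}_\zeta(F)\,\delta_\zeta
\]
on $\bar\Pi$. By canonical factorization in half-discs, $\dv FG=\dv F+\dv G$, and $F$ is locally Smirnov if and only if $\dv F\ge0$. A locally Smirnov function with boundary values in $L^2$ belongs to $H^2$ of small half-discs. For a subspace $M\ne0$ of $X$ we let $\dv M$ be the greatest lower bound of the measures $\dv G$, $0\ne G\in M$. In this notation, a nonzero $G\in X$ lies in $X_W$ if and only if $\dv G\ge\dv W$.

The class $\B$ has a Hadamard factorization, which is a case of the Nevanlinna--Govorov factorization \cite{Go}. We derive it by the classical passage to four dimensions (see \cite{Ku}), which will be needed again in Section~5. A point $P=(P',y)\in\R^3\times\R$ is said to \emph{lie over} $\lambda=|P'|+iy$. Write $\br P=(1+|P|^2)^{1/2}$ and $\br\zeta=(1+|\zeta|^2)^{1/2}$. If $P$ lies over $\lambda$, the mean of $|P-Q|^{-2}$ over all $Q$ lying over $\zeta$ is
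\[
\kappa(\lambda,\zeta)=\frac1{2x\xi}\log\left|\frac{\lambda+\bar\zeta}{\lambda-\zeta}\right|,
\]
to be read as $|\lambda-\zeta|^{-2}$ when $\xi=0$. In $\R^4$ as well as in the plane we have
\begin{equation}\label{far}
\big||P-Q|^{-2}-\br Q^{-2}\big|\le16r\br Q^{-3}\qquad(r\ge1,\ |P|\le2r,\ \br Q\ge8r),
\end{equation}
because $|P-Q|$ and $\br Q$ differ by at most $3r$.

\begin{prop}\label{hadamard}
Let $F\in\B$, and put $\sigma=\sigma_F=\dv F-\pi^{-1}\log|F(i\eta)|\,d\eta$.
\begin{enumerate}
\item The function $x^{-1}\log|F(\lambda)|$ lifts to a subharmonic function on $\R^4$. Moreover,
\begin{equation}\label{growth}
\int_{|\zeta|\le r}\br\zeta^{-2}\,d\sigma=O(\log r)\qquad(r\to\infty),
\end{equation}
and for some real $a$,
\begin{equation}\label{rep}
\frac{\log|F(\lambda)|}x=a+\int\big(\br\zeta^{-2}-\kappa(\lambda,\zeta)\big)\,d\sigma(\zeta).
\end{equation}
\item Conversely, let $a\in\R$, and let $\sigma\ge0$ be a measure on $\bar\Pi$ which satisfies \eqref{growth} and has the form $\sum2\xi_n\delta_{\zeta_n}$ in $\Pi$. Then \eqref{rep} defines a function $F\in\B$, up to a unimodular constant, with $\sigma_F=\sigma$.
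\item The \emph{type} $\tau(F)=\sup_\Pi x^{-1}\log|F|$ equals $a+\int\br\zeta^{-2}d\sigma\in(-\infty,\infty]$. In particular, $\tau(F_1F_2)=\tau(F_1)+\tau(F_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
(\textit a) The Laplacian of the lift of $u/x$ is the lift of $(\nabla^2u)/x$. Hence the lift $V$ of $x^{-1}\log|F|$ is subharmonic off the axis $P'=0$. The axis is polar and $V\le C\log(2+|P|)$, so $V$ extends subharmonically to $\R^4$. Let $\tilde\sigma$ be its Riesz measure, normalized for the kernel $|P-Q|^{-2}$. Jensen's formula gives \eqref{growth} for $\tilde\sigma$. Hadamard's theorem for subharmonic functions of order less than one \cite[Theorem~4.2]{HK} gives
\begin{equation}\label{rep4}
V(P)=a+\int\big(\br Q^{-2}-|P-Q|^{-2}\big)\,d\tilde\sigma(Q).
\end{equation}
By rotational symmetry this is \eqref{rep}, with $\sigma$ the image of $\tilde\sigma$ in $\bar\Pi$.

The part of $\sigma$ in $|\zeta|\le R$ contributes to $\log|F|$ a Green potential, a Poisson integral, and a multiple of $x$. The rest contributes a harmonic function which is $O(x)$ in $|\lambda|\le R/2$. This identifies $\sigma$ with $\sigma_F$.

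(\textit b) By \eqref{far} and \eqref{growth}, the integral in \eqref{rep} converges away from the $\zeta_n$ and is at most $C\log(2+|\lambda|)$. After multiplication by $x$ it is harmonic apart from logarithmic singularities with integer coefficients. It therefore defines an $F\in\B$, and $\sigma_F=\sigma$ as above.

(\textit c) The inequality $\le$ is clear. The mean of $V$ over the sphere $|P|=r$ is $a+\int(\br Q^{-2}-\max(r,|Q|)^{-2})\,d\tilde\sigma$, which increases to the stated value as $r\to\infty$.
\end{proof}

We record some consequences. Outer functions have type $0$. By the Phragm\'en--Lindel\"of principle, applied first in a strip and then in $\Pi$,
\begin{equation}\label{PL}
F\in\B,\quad|F|\le Ce^{sx}\text{ for }x\ge\tfrac12\quad\Longrightarrow\quad\tau(F)\le s .
\end{equation}
Lemma~\ref{bounds} shows that $\vartheta_GG\in\B$ for $0\ne G\in X$. Hence every subspace $M\ne0$ of $X$ has the same divisor as some generalized inner function. If $W$ is generalized inner and $0\ne G\in X_W$, then $\vartheta_GG/W\in\B$ by Proposition~\ref{hadamard}, and we define
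\[
\tau_W(G)=\tau(\vartheta_GG/W).
\]
Multiplication of $G$ by an outer function changes neither $\dv G$ nor $\tau_W(G)$. Since a function in $N^+(\Pi)$ with boundary values in $L^2$ belongs to $H^2(\Pi)$,
\begin{equation}\label{XWa}
X_{W,a}=\{0\}\cup\{G\in X_W\setminus\{0\}\colon\tau_W(G)\le a\}.
\end{equation}

\begin{proof}[Proof of Theorem A\,(b)]
Both sets are clearly invariant linear subspaces. Convergence in $X$ implies convergence in $L^2(i\R)$ and $|W|=1$ there, so $X\cap WH^2(\Pi)$ is closed.

Suppose $G_n\in X_W$ and $G_n\to G\ne0$. The functions $F_n=\vartheta_{G_n}G_n$ converge locally uniformly in $\Pi$ to $F=\vartheta_GG$. By Lemma~\ref{bounds}, the lifts of $x^{-1}\log|F_n|$ are locally uniformly bounded above, so they converge in $L^1_{\rm loc}(\R^4)$. Thus $\sigma_{F_n}\to\sigma_F$ vaguely, and $\sigma_F\ge\dv W$. As $\dv W$ is singular with respect to length on $i\R$, it follows that $\dv G=\dv F\ge\dv W$.
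\end{proof}

\section{Near Invariance and the Classification}

We will use the following estimate, whose proof is postponed to Section~5.

\begin{prop}\label{key}
Let $f\in\B$ and $c\in\R$. There are a real number $b$ and an outer function $\vartheta$ such that, for all $g\in\B$,
\[
\log|fg|\le\Phi(x)+cx\ \text{ in }\Pi\quad\Longrightarrow\quad\log|\vartheta g|\le\Phi(x)+bx\ \text{ in }\Pi .
\]
If $\tau(f)=\infty$, then $b$ can be prescribed arbitrarily.
\end{prop}

The next proposition introduces the entire function mentioned in the introduction; compare Section~4 of \cite{ABBH}.

\begin{prop}\label{delta}
Let $M\ne0$ be invariant, let $K\in X\cap\B$ satisfy $\dv K\ge\dv M$, and suppose $K\notin M$. Then there is an entire function $\Delta\not\equiv0$ with the following properties.
\begin{enumerate}
\item $\Delta$ belongs to $H^2$ of the left half-plane.
\item There is a constant $C$ such that
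\begin{equation}\label{Dbound}
|\Delta(\lambda)G(\lambda)|\le C\big(|G(\lambda)|+\|G\||K(\lambda)|\big)\qquad(G\in M,\ x\ge\tfrac12).
\end{equation}
\item $\log^+|\Delta(\lambda)|=O(|\lambda|\log|\lambda|)$ as $\lambda\to\infty$.
\item $\vartheta_\Delta\Delta\in\B$ and $\tau(\vartheta_\Delta\Delta)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $h\in M^\perp$ with $\br{K,h}\ne0$. For $F\in X$ bounded on $i\R$, and $\lambda$ off the support of $\mu$, put
\[
C_F(\lambda)=\int\frac{F(w)\overline{h(w)}}{w-\lambda}\,d\mu(w).
\]
The line $i\R$ contributes the Cauchy integral of an $L^2$ function, and the other lines contribute a function holomorphic in $x<1/2$. Hence $C_F$ belongs locally to $H^2$ on either side of $i\R$, and its boundary values from the right and from the left satisfy
\begin{equation}\label{jump}
C_F^+-C_F^-=-F\bar h .
\end{equation}
Minkowski's inequality, applied to the lines $x\ge1/2$, shows that $C_F$ belongs to $H^2$ of the left half-plane. We define $\Delta=C_K$ for $x<0$. Since $\lambda C_K(\lambda)\to-\br{K,h}$ as $\lambda\to-\infty$, we have $\Delta\not\equiv0$.

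Let $G\in M$ be nonzero and bounded on $i\R$. Define a meromorphic function $\Delta_G$ in $\Pi$ by
\begin{equation}\label{Ddef}
G(\lambda)\Delta_G(\lambda)=\Big\langle\frac{G(\lambda)K(w)-K(\lambda)G(w)}{w-\lambda},\,h(w)\Big\rangle .
\end{equation}
The vector on the right depends holomorphically on $\lambda$, by Proposition~\ref{model}(\textit c). For $0<x<1/2$,
\begin{equation}\label{Dstrip}
\Delta_G=C_K-KC_G/G .
\end{equation}
By invariance, $C_G=0$ for $x<0$. It follows from \eqref{jump} that $\Delta_G$ has boundary values $C_K^-$. These do not depend on $G$, and $\Delta_G$ is locally of bounded type, so $\Delta_G$ does not depend on $G$. We define $\Delta=\Delta_G$ in $\Pi$.

Given $\lambda_0\in\Pi$, we may choose $G$ so that $K/G$ is holomorphic at $\lambda_0$. Hence $\Delta$ has no poles in $\Pi$. If $C_K-\Delta\not\equiv0$ in $0<x<1/2$, then \eqref{Dstrip} shows that its singular measure is at least $s_K-s_G$ for every $G$. Since $\dv K\ge\dv M$, this singular measure is nonnegative. So $\Delta$ is locally Smirnov, with boundary values $C_K^-\in L^2$, and therefore belongs locally to $H^2$ on the right of $i\R$. Its boundary values from the two sides agree, and Morera's theorem shows that $\Delta$ is entire. This proves (\textit a).

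By density, \eqref{Ddef} holds with $\Delta$ in place of $\Delta_G$ for all $G\in M$. Proposition~\ref{model}(\textit c) now gives
\begin{equation}\label{Dall}
|\Delta G|\le C(1+1/x)\big(|G|+\|G\||K|\big)\qquad\text{in }\Pi,
\end{equation}
and (\textit b) follows.

For (\textit c), fix $G\in M\cap\B$ and $r\ge2$. By \eqref{far}, \eqref{growth}, and \eqref{rep},
\[
-\log|G(\lambda)|\le Cr\log r+\int_{\br\zeta<8r}x\kappa(\lambda,\zeta)\,d\sigma_G(\zeta)\qquad(\lambda\in\Pi,\ |\lambda|\le r).
\]
We have $\int_\R x\kappa(\lambda,\zeta)\,dy\le\pi$ and $\sigma_G\{\br\zeta<8r\}=O(r^2\log r)$. Hence the area integral of $\log^+(1/|G|)$ over this half-disc is $O(r^3\log r)$. Using \eqref{Dall} in $\Pi$ and the bound $|\Delta|\le C/|x|$ on the left, we obtain the same estimate for the integral of $\log^+|\Delta|$ over $|\lambda|\le r$. Subharmonicity gives (\textit c).

The function $\vartheta_\Delta\Delta$ is bounded by $1$ on $i\R$. In the half-disc of radius $2\br\lambda$ about $0$, the circular arc has harmonic measure $O(x/\br\lambda)$ at $\lambda$. So (\textit c) implies that $\vartheta_\Delta\Delta\in\B$. If its type were at most $0$, then $\Delta$ would belong to $H^2(\Pi)$, and (\textit a) would force $\Delta\equiv0$.
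\end{proof}

The first part of this argument also applies to $K\in M$, where it gives $\Delta\equiv0$. By \eqref{Ddef}, $M$ is then nearly invariant away from its common zeros, which recovers the index theorem of \cite{ARS} for $X$.

\begin{prop}\label{finite}
Let $M\ne0$ be invariant, let $W$ be generalized inner with $\dv W=\dv M$, and put
\[
a(M)=\sup\{\tau_W(G)\colon0\ne G\in M\}.
\]
Then $X_{W,a}\subset M$ for every real $a\le a(M)$.
\end{prop}

\begin{proof}
Suppose $K\in X_{W,a}\setminus M$. By Proposition~\ref{model}(\textit b) we may replace $K$ by $\vartheta_KK$, so that $K\in\B$ and $|K/W|\le e^{ax}$. Let $\Delta$ be given by Proposition~\ref{delta}, and put $f=\vartheta_\Delta\Delta$. Since $\tau(f)>0$, there is $G\in M\cap\B$ such that $F=G/W$ satisfies $\tau(f)+\tau(F)>a$. By \eqref{Dbound},
\begin{equation}\label{DF}
|\Delta F|\le C(|F|+e^{ax})\qquad(x\ge\tfrac12).
\end{equation}
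If $\tau(F)<\infty$, then \eqref{PL} gives $\tau(f)+\tau(F)\le\max(\tau(F),a)$, a contradiction.

Suppose $\tau(F)=\infty$. Let $u_1=\log^+|Fe^{-a\lambda}|$ in $\Pi$ and $u_1=0$ elsewhere. By \eqref{DF} and Proposition~\ref{delta}(\textit a), there is a constant $C_1$ such that $|\Delta|\le C_1$ for $x\le-1$, and also wherever $x\ge1$ and $u_1>0$. Let $u_2=\log^+|\Delta/C_1|$. Both $u_1$ and $u_2$ are continuous, nonconstant, subharmonic in the plane, and $O(|\lambda|\log|\lambda|)$.

Let $\theta_j(t)$ be the angular measure of $\{u_j>0\}$ on the circle $|\lambda|=t$. Then $\theta_1+\theta_2\le\pi+O(1/t)$, and so $\pi/\theta_1+\pi/\theta_2\ge4-o(1)$. The Carleman--Tsuji inequality \cite[Section~8.1]{Ha} states that, for a suitable $r_0$ and all large $r$,
\[
\log\max_{|\lambda|=r}u_j\ge\pi\int_{r_0}^{r/2}\frac{dt}{t\theta_j(t)}-C .
\]
Adding the two inequalities gives $(2+o(1))\log r\ge(4-o(1))\log r$, which is absurd.
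\end{proof}

\begin{prop}\label{dense}
Let $W$ be generalized inner, and suppose $X_W\ne0$.
\begin{enumerate}
\item $\log|\vartheta W|\le\Phi(x)+bx$ for some outer function $\vartheta$ and some real $b$.
\item For every real $a$, the space $X_{W,a}$ is nonzero and has divisor $\dv W$.
\item The union of the spaces $X_{W,a}$, $a\in\R$, is dense in $X_W$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $0\ne G\in X_W$. Part (\textit a) is Proposition~\ref{key} for $f=\vartheta_GG/W$ and $g=W$; its hypothesis holds by Lemma~\ref{bounds}(\textit a). By Lemma~\ref{bounds}(\textit b), the function $\vartheta We^{-s\lambda}/(\lambda+1)$ then belongs to $X$ for all $s\ge b+1$. This proves (\textit b).

Let $M$ be the closure of the union in (\textit c). It is invariant, and $\dv M=\dv W$ by (\textit b). Suppose $M\ne X_W$. Then there is $K\in X_W\cap\B$ outside $M$. Let $\Delta$ be given by Proposition~\ref{delta}, and put $f=\vartheta_\Delta\Delta$. We claim that there is $A\in\B$ with $0<\tau(A)<\infty$ such that
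\begin{equation}\label{mult}
AG\in X,\qquad\|AG\|\le C\|G\|\qquad(G\in M).
\end{equation}
Any $A\in\B$ of finite type is bounded in vertical strips and bounded by $1$ on $i\R$. So only the terms of \eqref{norm} with $n\ge1$ need to be estimated.

If $\tau(f)<\infty$, we take $A=f$, and \eqref{mult} follows from \eqref{Dbound}.

Suppose $\tau(f)=\infty$. Let $G\in M$ with $\|G\|=1$, and put $g=\vartheta_GG$. By \eqref{Dbound} and Lemma~\ref{bounds}, $|fg|\le Ce^{\Phi(x)}$ for $x\ge1/2$. Since $fg\in\B$, the three-lines theorem gives $\log|fg|\le\Phi(x)+cx$ in $\Pi$, with $c$ independent of $G$. Proposition~\ref{key} with $b=-2$ yields an outer function $\vartheta$, also independent of $G$, such that $\log|\vartheta\vartheta_GG|\le\Phi(x)-2x$. Put $A=\vartheta e^\lambda/(\lambda+1)$, so that $\tau(A)=1$. By Lemma~\ref{bounds}(\textit b), the norm of $A\vartheta_GG$ is bounded by an absolute constant. Since $|\vartheta_G|\ge e^{-4}$ for $x\ge1/2$, the claim follows.

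By \eqref{XWa} and \eqref{mult}, $A$ multiplies $X_{W,a}$ into $X_{W,a+\tau(A)}$. Therefore $AM\subset M$, and $\|A^nG\|\le C^n\|G\|$ for all $n$ and all $G\in M$. As point evaluations are bounded, this forces $|A|\le C$ in $\Pi$. Then $\tau(A)\le0$ by \eqref{PL}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A\,(c)]
Let $M\ne0$ be invariant, and let $W$ be any generalized inner function with $\dv W=\dv M$. Then $M\subset X_{W,a(M)}$. If $a(M)<\infty$, equality holds by Proposition~\ref{finite}, and $e^{a(M)\lambda}W$ is generalized inner. If $a(M)=\infty$, equality holds by Propositions~\ref{finite} and~\ref{dense}(\textit c). In both cases,
\begin{equation}\label{final}
M=X_{W,a(M)}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem B]
(\textit a) Necessity is Proposition~\ref{dense}(\textit a). Conversely, let $p$ be a positive harmonic majorant and $\tilde p$ its conjugate. Then $We^{-p-i\tilde p-\lambda}/(\lambda+1)$ belongs to $X_W$, by Lemma~\ref{bounds}(\textit b).

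(\textit b) Let $a_0=a(X_W)$. By \eqref{final} and Proposition~\ref{dense}(\textit b), the list of subspaces is as stated, and $X_{W,a_0}=X_W$. By Proposition~\ref{dense}(\textit c), $a_0$ is the supremum of the \emph{finite} values of $\tau_W$ on $X_W$. Multiplication by $e^{-s\lambda}$, $s>0$, lowers $\tau_W$ by $s$, so $\tau_W$ takes every real value below $a_0$. The chain is therefore strictly increasing.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $G=\Psi f$, and choose $W$ with $\dv W=\dv G$. By \eqref{final}, $G$ generates the subspace $X_{W,\tau_W(G)}$. The function $\Psi1=\Gamma(\lambda+\frac12)$ has divisor $0$ and infinite type. So $G$ is cyclic if and only if $\dv G=0$ and $G$ lies in no $e^{a\lambda}H^2(\Pi)$. The last condition says that the function $\varphi$ in \eqref{mellin} has unbounded support.

The Szeg\H o kernel at $z$ corresponds to $\varphi(t)=(1-\bar z)^{-1}t^{1/2}e^{-t/(1-\bar z)}$. Hence, in general,
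\[
f(z)=\frac1{1-z}\int_0^\infty\varphi(t)t^{-1/2}e^{-tz/(1-z)}\,dt .
\]
Up to a constant factor, multiplication by $S^\alpha$ translates $t^{-1/2}\varphi$ to the right by $2\alpha$. Thus $f\perp S^\alpha H^2$ if and only if $\varphi$ vanishes on $(2\alpha,\infty)$.
\end{proof}

\section{A Growth Estimate}

It remains to prove Proposition~\ref{key}. We first need a weak-type inequality, which we obtain by the usual Calder\'on--Zygmund argument.

\begin{lem}\label{weak}
Let $s$ be a finite positive measure on $\R$, and put $u(\lambda)=\int|\lambda-i\eta|^{-2}ds(\eta)$. Then the set $\{\lambda\in\Pi\colon u(\lambda)>1/4\}$ has area at most $Cs(\R)$, where $C$ is absolute.
\end{lem}

\begin{proof}
Let $I$ run through the maximal dyadic intervals with $s(I)>|I|^2$. They are disjoint, $\sum|I|^2\le s(\R)$, and $s(I)\le4|I|^2$. They also carry $s$, because a bounded set which misses them is covered by $O(2^n)$ dyadic intervals of mass at most $4^{-n}$ each.

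Let $E$ be the union of the squares $(0,|I|)\times I$. The rectangles $(0,|I|)\times3I$ have total area at most $3s(\R)$. If $\lambda$ lies outside all of them, then $|\lambda+\bar w|\le3|\lambda-i\eta|$ for $\eta\in I$ and $w\in(0,|I|)\times I$. Hence
\[
u(\lambda)\le36\int_E\frac{dA(w)}{|\lambda+\bar w|^2},
\]
where $dA$ is area measure. The integral operator with this kernel is bounded on $L^2(\Pi)$. Indeed, Minkowski's inequality in $y$ reduces it to the kernel $\pi/(x+\re w)$, to which Hilbert's inequality applies. Since $E$ has area at most $s(\R)$, Chebyshev's inequality completes the proof.
\end{proof}

Fix $f$ and $c$ as in Proposition~\ref{key}, and let $\sigma=\sigma_f$. Write $t=\br\zeta$, and define
\[
L(r)=\int\frac r{t^2(r+t)}\,d\sigma,\qquad m(r)=rL'(r)=\int\frac r{t(r+t)^2}\,d\sigma .
\]
These are finite by \eqref{growth}. The function $L$ is nondecreasing, and $L(r)\to\infty$ if $\tau(f)=\infty$. Since $m(r')\ge m(r)/2$ for $r/2\le r'\le r$,
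\begin{equation}\label{sum}
\sum_{r=1,2,4,\ldots}m(r)e^{-L(r)/2}\le\frac2{\log2}\int_{1/2}^\infty L'(r)e^{-L(r)/2}\,dr<\infty .
\end{equation}
Below, $g\in\B$ is any function with $\log|fg|\le\Phi(x)+cx$, and $v=x^{-1}\log|g|$. Constants may depend on $f$ and $c$, but not on $g$ or $r$.

\begin{lem}\label{local}
For each $r\ge1$ there are measurable functions $R_r,R_r^*\ge0$ on $\R$, independent of $g$, with the following properties.
\begin{enumerate}
\item $R_r\le26r$, and $R_r^*(y')\ge R_r(y)/2$ whenever $|y'-y|\le R_r(y)/2$.
\item $\int_{-3r}^{3r}R_r^*\,dy\le Cr^2m(r)$.
\item For $\lambda\in\Pi$ with $|\lambda|\le2r$,
\[
v(\lambda)\le\log^+\max(x,R_r(y))+C_1-\tfrac34L(r).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ lie over $\lambda$. We apply the sub-mean value inequality to the lift of $v$ on the sphere in $\R^4$ with centre $P$ and radius $R$. On this sphere, $v$ is at most $\log^+(x+R)+c$ minus the lift of $x^{-1}\log|f|$. The mean of $|\cdot-Q|^{-2}$ over the sphere is $\max(R,|P-Q|)^{-2}$, and $|P-Q|\ge|\lambda-\zeta|$ when $Q$ lies over $\zeta$. So \eqref{rep4} gives, for every $R>0$,
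\begin{equation}\label{mean}
v(\lambda)\le\log^+(x+R)+C+\int I_R\,d\sigma,\qquad I_R(\zeta)=\max(R,|\lambda-\zeta|)^{-2}-t^{-2}.
\end{equation}
By \eqref{far}, $I_R\le16rt^{-3}$ when $t\ge8r$.

\emph{Case 1: $m(r)>1$.} We average \eqref{mean} over $R\ge64r$ with respect to the probability measure $64rR^{-2}dR$. If $R\ge2t$, then $I_R\le-\frac34t^{-2}$. For $t\le32r$ this applies to all $R\ge64r$. For $t>32r$ it applies with probability $32r/t$, so the average of $I_R$ is at most $-24rt^{-3}+16rt^{-3}$. In either case the average is at most $-\frac34rt^{-2}(r+t)^{-1}$. Hence
\[
v(\lambda)\le\log r+C-\tfrac34L(r),
\]
and we may take $R_r=R_r^*=r$.

\emph{Case 2: $m(r)\le1$.} Let $\sigma_r$ be the restriction of $\sigma$ to $\{t<8r\}$. The definitions of $m$ and $L$ give
\[
\sigma_r(\bar\Pi)\le648r^2m(r),\qquad r\int_{t\ge8r}t^{-3}d\sigma\le2,\qquad\int t^{-2}d\sigma_r\ge L(r)-2 .
\]
Put
\[
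u(R+iy)=\int\frac{d\sigma_r(\zeta)}{R^2+(y-\eta)^2}.
\]
Then \eqref{mean} implies
\[
v(\lambda)\le\log^+(x+R)+C-L(r)+2u(R+iy).
\]
The function $u$ decreases in $R$. Let $R_r(y)$ be the infimum of those $R>0$ with $u(R+iy)\le1$, and define $R_r^*(y)$ in the same way with $1/4$ in place of $1$. The choice $R=\max(x,R_r(y))$ gives (\textit c). Lemma~\ref{weak}, applied to the projection of $\sigma_r$ on the imaginary axis, gives (\textit b).

For (\textit a), note first that $R_r^2\le\sigma_r(\bar\Pi)\le648r^2$. If $R=R_r(y)>0$ and $|y'-y|\le R/2$, then
\[
(R/2)^2+(y'-\eta)^2\le2\big(R^2+(y-\eta)^2\big).
\]
Hence $u(R/2+iy')\ge\frac12u(R+iy)=\frac12$, and so $R_r^*(y')\ge R/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose $b$ and a power of two $r_0\ge1$ such that
\[
C_1-b-\tfrac14L(r)\le-\log300\qquad(r\ge r_0).
\]
This is always possible with $b$ large. If $\tau(f)=\infty$, it is possible for every $b$. For $r=r_0,2r_0,4r_0,\ldots$ let $k_r=e^{-L(r)/2}R_r^*$ on the set $r/2\le|y|\le3r$, and $k_r=0$ elsewhere. Put $k=\sum k_r$. By Lemma~\ref{local}(\textit b) and \eqref{sum},
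\[
\int_\R\frac{k(y)}{1+y^2}\,dy<\infty .
\]
Let $p$ be the Poisson integral of $k$ in $\Pi$. We claim that
\begin{equation}\label{claim}
\log|g(\lambda)|-\Phi(x)-bx\le p(\lambda)\qquad(\lambda\in\Pi,\ |\lambda|\ge r_0).
\end{equation}

Choose one of the above values of $r$ with $r\le|\lambda|\le2r$, and put $\rho=R_r(y)e^{-L(r)/2}/300$. By Lemma~\ref{local}(\textit c), the left side of \eqref{claim} is at most
\[
x\big(\log^+(R_r(y)/x)-\tfrac12L(r)-\log300\big).
\]
This is nonpositive unless $x<\rho$, in which case it equals $x\log(\rho/x)\le\rho$.

Suppose $x<\rho$. Since $\rho<r/10$, the interval $|y'-y|\le\rho/2$ lies in the set $r/2\le|y'|\le3r$. By Lemma~\ref{local}(\textit a), $k_r\ge150\rho$ on this interval. Its harmonic measure at $\lambda$ is at least $\frac2\pi\arctan\frac12>\frac14$. Hence $p(\lambda)\ge\rho$, which proves \eqref{claim}.

For $|\lambda|\le r_0$, Lemma~\ref{local} with $r=r_0$ bounds the left side of \eqref{claim} by a constant $C_2\ge0$. The outer function with $\log|\vartheta|=-C_2-p$ does not depend on $g$, and it satisfies $\log|\vartheta g|\le\Phi(x)+bx$ throughout $\Pi$.
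\end{proof}

This completes the proofs of Theorems~A and~B and of Corollary~C.

\end{document}
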